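\documentclass[a4paper]{amsart}
\usepackage{amssymb, hyperref}

\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\End}{End}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pR}{\mathbf{R}}
\newcommand{\ca}{$C^*$-al\-ge\-bra}

\newtheorem{lma}{Lemma}[section]
\numberwithin{equation}{lma}
\newtheorem{thm}[lma]{Theorem}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{prp}[lma]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{pgr}[lma]{}
\newtheorem{dfn}[lma]{Definition}
\newtheorem{exa}[lma]{Example}
\newtheorem{qst}[lma]{Question}

\title[Ranks of projections and $K_1$-injectivity]{Ranks of projections in simple $C^*$-algebras and the $K_1$-injectivity problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L05, 46L80; Secondary 19B10, 19K14, 46L09, 46L35.}

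\begin{document}

\begin{abstract}
Let $M$ be a countable, simple, conical monoid.
We show that $M$ is the Murray--von Neumann semigroup of a separable, unital, simple \ca.
The proof rests on a \ca{}ic version of Bergman's theorem on universal isomorphisms of projective modules, which also confirms the conjecture of Ara and Goodearl on separated graphs.

The same method yields a homotopy invariant of unitaries that is not determined by $K$-theory.
We deduce that a unital, properly infinite \ca{} need not be $K_1$-injective, even if it is simple.
\end{abstract}

\maketitle

\section{Introduction}

Two elementary facts describe the projections in complex matrix algebras:
\begin{itemize}
\item
\emph{Range}:
Through the rank, equivalence classes of projections correspond to the numbers $0,1,2,\ldots$.
\item
\emph{Homotopy}:
Any two equivalences between given projections are homotopic, because the unitary groups are connected.
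\end{itemize}
Both facts survive for matrices over a $\mathrm{II}_1$ factor, where the ranks fill out $[0,\infty)$.

For a unital \ca{} $A$, the universal rank of a projection is its class in the Murray--von Neumann semigroup $V(A)$.
The failure of the second fact is measured by the group $U(A)/U_0(A)$ of homotopy classes of unitaries.
These are the basic objects of nonstable $K$-theory.

Under regularity assumptions they are well understood.
If $A$ has stable rank one, then $V(A)$ embeds into $K_0(A)$ and $U(A)/U_0(A)\cong K_1(A)$, by work of Rieffel \cite{Rie83, Rie87}.
For separable, simple, non-elementary algebras of this kind, Thiel \cite{Thi20} determined the ranks of all positive operators and derived many cases of the Toms--Winter conjecture.
That conjecture is now a theorem; see \cite{Thi26, EHS26, OAI26}.
In this paper we ask what remains of the two facts when regularity is dropped.

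The monoid $V(A)$ is \emph{conical}: a sum is zero only if both summands are.
It is countable if $A$ is separable.
If $A$ is simple, then $V(A)$ is \emph{simple}: each of its nonzero elements is an order unit.
The range problem asks whether there are further restrictions.

\begin{qst}
\label{qst:range}
Is every conical monoid of the form $V(A)$ for a \ca{} $A$?
Can $A$ be chosen simple if the monoid is simple?
\end{qst}

The monoids that have been realized include:
\begin{enumerate}
\item
positive cones of dimension groups, by Effros--Handelman--Shen \cite{EHS80};
\item
positive cones of weakly unperforated, simple ordered groups, by Elliott \cite{Ell96}, and groups with an adjoined zero, by R{\o}rdam \cite{Ror95};
\item
certain perforated cones, by Villadsen \cite{Vil98} and Elliott--Villadsen \cite{EV00};
\item
graph monoids, by Ara--Moreno--Pardo \cite{AMP07}.
\end{enumerate}

For rings, the first part of Question~\ref{qst:range} was answered by Bergman and Bergman--Dicks \cite{Ber74, BD78}.
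They compute the effect on $V$ of making two projective modules isomorphic in the universal way.
Their arguments reduce the degree of noncommutative polynomials and do not pass to completions.
Ara and Goodearl \cite[Section~7]{AG11} conjectured that the answer is nevertheless the same for the \ca{}s of separated graphs.
An early result in this direction is the computation of the positive cone of $K_0(M_k*M_l)$ for certain $k$ and $l$ by R{\o}rdam--Villadsen \cite{RV98}.

We prove the analogue of Bergman's theorem over every unital \ca.
Let $B\langle p\sim q\rangle$ denote the universal \ca{} over $B$ in which the projections $p$ and $q$ are equivalent.

\begin{thm*}[\ref{prp:Bergman}]
Let $B$ be a unital \ca, and let $p$ and $q$ be nonzero projections in matrix algebras over $B$.
Then $V(B\langle p\sim q\rangle)\cong V(B)/([p]=[q])$.
\end{thm*}

This computes $V$ for full free products amalgamated over finite-dimensional algebras, proves the conjecture of Ara and Goodearl, and realizes every conical monoid; see Corollaries~\ref{prp:freeProduct} and~\ref{prp:separated}.
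We then settle the second part of Question~\ref{qst:range} for countable monoids.

\begin{thm*}[\ref{prp:simple}]
Let $M$ be a countable, simple, conical monoid, and let $u\in M$ be nonzero.
Then there is a separable, unital, simple \ca{} $A$ with $(V(A),[1])\cong(M,u)$.
\end{thm*}

Thus the behaviour of projections discovered by Villadsen \cite{Vil98} and R{\o}rdam \cite{Ror03} is part of a general picture: simplicity imposes only the obvious conditions on~$V(A)$.
Their examples are nuclear, which we do not claim for ours.

We turn to the second fact.
A unital \ca{} $A$ is \emph{$K_1$-injective} if the map $U(A)/U_0(A)\to K_1(A)$ is injective.
Besides algebras with stable rank one, this holds for simple, purely infinite algebras, by Cuntz \cite{Cun81}, and for $\mathcal{Z}$-stable algebras, by Jiang \cite{Jia97}.
It also holds for simple, pure algebras whose quasitraces are traces \cite{EHS26}.
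Toms has announced a simple \ca{} that is not $K_1$-injective; see the introduction of \cite{EHS26}.

A unital \ca{} is \emph{properly infinite} if it contains two isometries with orthogonal ranges.
Such an algebra contains all its matrix algebras as corners, so one might expect stabilization to make no difference.
The following problem was studied by Blanchard--Rohde--R{\o}rdam \cite{BRR08} and is recorded in \cite{STW25}.
To our knowledge it has remained open.

\begin{qst}
\label{qst:K1}
Is every unital, properly infinite \ca{} $K_1$-injective?
\end{qst}

\begin{thm*}[\ref{prp:K1}, \ref{prp:K1simple}]
The full unital free products $\OO_2*\OO_2$ and $\OO_\infty*\OO_\infty$ are not $K_1$-injective.
There is a separable, unital, simple \ca{} $A$ that contains $\OO_2$ unitally and such that $U(A)/U_0(A)$ contains a nonabelian free group.
\end{thm*}

\subsection*{Methods}
Unstable phenomena in \ca{}s are usually detected by characteristic classes of vector bundles.
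We use the eigenvalues of finite Hermitian matrices instead.
Set $A:=B\langle p\sim q\rangle$, and let $w$ be the adjoined partial isometry.
There are four steps.

First, we study \emph{pencils} $\alpha-\beta w$ with coefficients over $B$.
Such a pencil is left invertible over $A$ exactly when a scalar Hermitian matrix, which we call a \emph{Lyapunov form}, satisfies a certain inequality over $B$; see Proposition~\ref{prp:Lyapunov}.

Second, we show that an invertible Lyapunov form identifies the cokernel of the pencil with a module induced from $B$.
When an eigenvalue of the form passes through zero, this $B$-module trades one summand $pB$ for one summand $qB$.
The Lyapunov forms make up a convex set, and this gives Theorem~\ref{prp:Bergman}.

Third, we record at each such trade the class of the complementary summand.
This produces a word in the free group on the set $V(B)$, and the word is a homotopy invariant; see Theorem~\ref{prp:Theta}.

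Fourth, we make the algebras simple.
We place a new, very small projection under a given positive element and then make that projection full.
An index argument shows that its class does not appear in the subalgebra that we retain.

Several ingredients have classical sources.
The trades are Bergman's `free transfers' \cite{Ber74}.
The reduction to pencils is Higman's linearization \cite{Hig40}, in the form of the Mayer--Vietoris presentations of Waldhausen \cite{Wal78}.
For $B=\CC$, Proposition~\ref{prp:Lyapunov} is a case of the Kalman--Yakubovich--Popov lemma.
Its proof follows the separation arguments of \cite{Ran96} and of noncommutative Positivstellens\"atze such as \cite{HMP04}.
Lemma~\ref{prp:cokernel} is modelled on the splitting of linear clutching functions by Atiyah--Bott \cite{AB64}, and the invariant of the third step is a labelled spectral flow.
The compression in the fourth step is related to constructions of Choi \cite{Cho80} and Ara--Exel \cite{AE14}.

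\section{Preliminaries}

\subsection{Monoids and modules}

\begin{pgr}
All monoids are commutative, and $\NN=\{0,1,2,\ldots\}$.
We write $x\leq y$ if $x+z=y$ for some $z$.
An element $u$ is an \emph{order unit} if every element lies below a multiple of $u$.
Given $x,y\in M$, we let $M/(x=y)$ denote the quotient by the congruence generated by $(x,y)$.
Two elements have the same image in it if and only if they are joined by finitely many steps $z+x\leftrightarrow z+y$.
\end{pgr}

\begin{pgr}
\label{pgr:modules}
Let $B$ be a unital \ca.
By a \emph{$B$-module} we mean a finitely generated, projective right module.
We regard it as a Hilbert module $fB^n$, for a projection $f\in M_n(B)$.
The isomorphism classes form the conical monoid $V(B)$.

A representation $H$ of $B$ turns a module $P=fB^n$ into the Hilbert space $P\otimes_BH=fH^n$, and it turns module maps into operators.
By the GNS construction for $M_n(B)$, every state on $\End(P)$ is a vector state on $P\otimes_BH$ for some $H$.

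A module map $x$ is \emph{split} if it has a left inverse, or equivalently if $x^*x$ is invertible.
If $x^*x$ is not invertible, then some state vanishes on it.
Hence $x$ is split if and only if it is injective in every representation.
The split maps form an open set on which the range projection is continuous.
In particular, $[\coker x]\in V(B)$ is locally constant.

For a unital inclusion $B\subseteq A$, we write $P_A:=P\otimes_BA$ and $x_A:=x\otimes 1$.
Note that $x$ is split if and only if $x_A$ is, and that $P_A=0$ implies $P=0$.
\end{pgr}

\subsection{Adjoining a partial isometry}

\begin{pgr}
Let $B$ be a unital \ca, and let $p,q\in M_n(B)$ be nonzero projections.
We let $B\langle p\sim q\rangle$ denote the universal \ca{} generated by a unital image of $B$ and the entries of an $n\times n$-matrix $w$ with $w^*w=p$ and $ww^*=q$.
Up to isomorphism over $B$, it depends only on $[p]$ and $[q]$.
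We have $M_n(B\langle p\sim q\rangle)=M_n(B)\langle p\sim q\rangle$, which usually allows us to assume $p,q\in B$.
\end{pgr}

\begin{lma}
\label{prp:adjoin}
Let $p,q\in B$ be nonzero projections, and set $A:=B\langle p\sim q\rangle$.
\begin{enumerate}
\item
Let $H$ be a representation of $B$, and let $\xi_1,\ldots,\xi_n\in pH$ and $\eta_1,\ldots,\eta_n\in qH$ have the same Gram matrix.
Then $H$ is contained, as a representation of $B$, in a representation of $A$ in which $w\xi_i=\eta_i$ for all $i$.
In particular, $B\to A$ is injective.
\item
The map $K_0(B)\to K_0(A)$ is surjective.
\end{enumerate}
\end{lma}
\begin{proof}
(1)
After adding to $H$ a sufficiently large multiple of a faithful representation, the spaces $pH$ and $qH$ have the same infinite dimension.
The isometry $\xi_i\mapsto\eta_i$ between finite-dimensional subspaces then extends to a unitary $pH\to qH$.

(2)
By continuity of $K_0$, we may assume that $B$ is separable.
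We use Thomsen's exact sequence \cite[Theorem~2.7]{Tho03}: if $A_1$ and $A_2$ are separable \ca{}s with a common finite-dimensional subalgebra $C$, then
\[
K_0(A_1)\oplus K_0(A_2)\to K_0(A_1*_CA_2)\to K_1(C)=0
\]
is exact, where the free product is the full one.
The projections $p\otimes e_{11}$ and $q\otimes e_{22}$ generate a unital copy of $\CC^3$ in $M_3(B)$.
Comparing universal properties, we get $M_3(A)=M_3(B)*_{\CC^3}(M_2\oplus\CC)$.
Since $K_0(\CC^3)\to K_0(M_2\oplus\CC)$ is surjective, the statement follows.
\end{proof}

\section{Pencils and Lyapunov forms}
\label{sec:pencils}

In this section, $B$ is a unital \ca, $p,q\in B$ are nonzero projections, and $A:=B\langle p\sim q\rangle$.

\begin{dfn}
A \emph{pencil} $\pR=(E,R,\alpha,\beta)$ consists of a finite-dimensional Hilbert space $E$, a $B$-module $R$, and $B$-linear maps $\alpha\colon E\otimes pB\to R$ and $\beta\colon E\otimes qB\to R$.
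Its \emph{operator} is
\[
T:=\alpha_A-\beta_A(1\otimes w)\colon E\otimes pA\to R_A.
\]
We call $\pR$ \emph{regular} if $T$ is split, and \emph{acyclic} if $T$ is invertible.

A \emph{solution} of $\pR$ is a pair $(\xi,\eta)\in(E\otimes pH)\oplus(E\otimes qH)$ with $\alpha\xi=\beta\eta$, where $H$ is a representation of $B$.
For a Hermitian operator $Q$ on $E$, we write $Q(\xi):=\langle(Q\otimes 1)\xi,\xi\rangle$.
We call $Q$ a \emph{Lyapunov form} for $\pR$ if
\[
Q(\xi)>Q(\eta)
\]
for every nonzero solution $(\xi,\eta)$.
The convex set of Lyapunov forms is denoted by~$L(\pR)$.
\end{dfn}

\begin{prp}
\label{prp:Lyapunov}
A pencil $\pR$ is regular if and only if $L(\pR)\neq\emptyset$.
For fixed $E$ and $R$, the condition $Q\in L(\pR)$ is open in $(Q,\alpha,\beta)$.
\end{prp}
\begin{proof}
Set $X:=(E\otimes pB)\oplus(E\otimes qB)$ and $Y:=(\alpha,-\beta)\colon X\to R$.
Let $\Sigma(\pR)$ be the compact, convex set of states $\varphi$ on $\End(X)$ with $\varphi(Y^*Y)=0$.
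By~\ref{pgr:modules}, these are the vector states of the solutions of norm one.
Set $\widetilde{Q}:=(Q\otimes 1)\oplus(-Q\otimes 1)\in\End(X)$.
Then $Q\in L(\pR)$ if and only if no state satisfies both $\varphi(Y^*Y)=0$ and $\varphi(\widetilde{Q})\leq 0$.
By compactness of the state space, this is an open condition.

Assume that $\pR$ is not regular.
Then $T\xi=0$ for some $\xi\neq 0$ in a representation of $A$.
With $\eta:=(1\otimes w)\xi$ we obtain a solution such that $Q(\xi)=Q(\eta)$ for every $Q$.
Hence $L(\pR)=\emptyset$.

Conversely, assume that $L(\pR)=\emptyset$.
The functionals $Q\mapsto\varphi(\widetilde{Q})$, for $\varphi\in\Sigma(\pR)$, form a compact, convex subset of a finite-dimensional space.
This set cannot be strictly separated from zero, so it contains zero.
Thus there is a nonzero solution $(\xi,\eta)$ with $Q(\xi)=Q(\eta)$ for all Hermitian $Q$.
This says that the coordinates of $\xi$ and of $\eta$ in an orthonormal basis of $E$ have the same Gram matrix.
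In particular, $\xi\neq 0$.
By Lemma~\ref{prp:adjoin}, we have $(1\otimes w)\xi=\eta$ in some representation of $A$.
Then $T\xi=0$, and $\pR$ is not regular.
\end{proof}

\begin{pgr}
Let $Q\in L(\pR)$, and let $E=E_-\oplus E_0\oplus E_+$ be the decomposition into the negative, zero and positive spectral subspaces of $Q$.
Let
\[
Y_Q\colon\big((E_-\oplus E_0)\otimes pB\big)\oplus\big((E_0\oplus E_+)\otimes qB\big)\to R
\]
be the restriction of $(\alpha,-\beta)$.
In any representation, a vector $(\xi,\eta)$ in the kernel of $Y_Q$ is a solution with $Q(\xi)\leq 0\leq Q(\eta)$, and is therefore zero.
Hence $Y_Q$ is split, and we set
\[
m(Q):=[\coker Y_Q]\in V(B).
\]
\end{pgr}

\begin{lma}
\label{prp:cokernel}
Let $Q\in L(\pR)$ be invertible.
Then the image of $m(Q)$ in $V(A)$ is $[\coker T]$.
\end{lma}
\begin{proof}
For $t\in[0,1]$, define a pencil $\pR_t=(E,R,\alpha_t,\beta_t)$ by
\[
\alpha_t(\xi_-+\xi_+):=\alpha(\xi_-+t\xi_+),\qquad
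\beta_t(\eta_-+\eta_+):=\beta(t\eta_-+\eta_+).
\]
We claim that $Q\in L(\pR_t)$.
Let $(\xi,\eta)$ be a nonzero solution of $\pR_t$.
Then $\xi':=\xi_-+t\xi_+$ and $\eta':=t\eta_-+\eta_+$ form a solution of $\pR$.
If it is nonzero, then
\[
Q(\xi)\geq Q(\xi')>Q(\eta')\geq Q(\eta).
\]
Otherwise $\xi_-=0$ and $\eta_+=0$, and again $Q(\xi)>Q(\eta)$.
This proves the claim.

By Proposition~\ref{prp:Lyapunov}, the operators $T_t$ of these pencils form a path of split maps, so their cokernels are isomorphic.
We have $T_1=T$.
Further, $T_0$ is the composition of the isomorphism $(1_{E_-}\otimes p)\oplus(1_{E_+}\otimes w)$ with $(Y_Q)_A$.
\end{proof}

\begin{lma}
\label{prp:wall}
Let $Q\in L(\pR)$, and let $Q'$ be sufficiently close to $Q$.
Among the $\dim\ker Q$ eigenvalues of $Q'$ that are close to zero, let $k_+$ be positive and $k_-$ be negative.
Then
\[
m(Q')=m(Q)+k_+[p]+k_-[q].
\]
\end{lma}
\begin{proof}
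Choose $\varepsilon>0$ such that $Q$ has no nonzero eigenvalue in $[-\varepsilon,\varepsilon]$.
Let $F_-$, $F_0$ and $F_+$ be the spectral subspaces of $Q'$ for $(-\infty,-\varepsilon)$, $[-\varepsilon,\varepsilon]$ and $(\varepsilon,\infty)$.
A unitary close to $1$ carries $E_-$, $E_0$ and $E_+$ onto these spaces.
Hence the restriction of $(\alpha,-\beta)$ to
\[
\big((F_-\oplus F_0)\otimes pB\big)\oplus\big((F_0\oplus F_+)\otimes qB\big)
\]
is split, with cokernel of class $m(Q)$.
To obtain $Y_{Q'}$, we remove $k_+$ copies of $pB$ and $k_-$ copies of $qB$ from the domain.
\end{proof}

\begin{lma}
\label{prp:acyclic}
Let $\pR$ be acyclic, and let $Q\in L(\pR)$.
Then $Q$ and $Y_Q$ are invertible.
\end{lma}
\begin{proof}
Choose an invertible $Q'\in L(\pR)$ close to $Q$.
By Lemmas~\ref{prp:cokernel} and~\ref{prp:wall}, the element $m(Q)+k_+[p]+k_-[q]$ becomes zero in $V(A)$, and $k_++k_-=\dim\ker Q$.
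Since $p$ and $q$ are nonzero, we get $k_+=k_-=0$ and $m(Q)=0$.
\end{proof}

\section{Bergman's theorem for \texorpdfstring{$C^*$}{C*}-algebras}

We keep the notation of Section~\ref{sec:pencils}.
Our first task is to express maps between induced modules through pencils.

\begin{pgr}
\label{pgr:chart}
Let $\pR$ be a regular pencil, and let $i\colon P\to R$ be $B$-linear.
We let $\bar{\imath}\colon P_A\to\coker T$ denote the induced map.
Assume that $\bar{\imath}$ is split.
Then
\[
(i_A,T)\colon P_A\oplus(E\otimes pA)\to R_A
\]
is split, and in particular so is $i$.
Composing $\alpha$ and $\beta$ with $R\to R/iP$, we obtain a regular pencil $\pR/i$ whose operator has cokernel $\coker\bar{\imath}$.
Every solution of $\pR$ is one of $\pR/i$, and thus $L(\pR/i)\subseteq L(\pR)$.

We call $i$ a \emph{chart} if $\bar{\imath}$ is an isomorphism.
Then $\pR/i$ is acyclic.
By Lemma~\ref{prp:acyclic}, every $Q\in L(\pR/i)$ is invertible, and $R$ is the direct sum of $iP$ and the range of $Y_Q$.
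Hence, with $m$ computed in $\pR$, we have
\begin{equation}
\label{eq:chart}
m(Q)=[P]\qquad\text{for every } Q\in L(\pR/i).
\end{equation}
\end{pgr}

\begin{pgr}
\label{pgr:glue}
A \emph{subpencil} $\pR'$ of a pencil $\pR$ is given by a subspace $E'\subseteq E$ and a direct summand $R'\subseteq R$ that contains $\alpha(E'\otimes pB)$ and $\beta(E'\otimes qB)$.
There is a quotient pencil on $E/E'$ and $R/R'$, and the operator of $\pR$ is block triangular.
If the quotient is acyclic, we call $\pR$ an \emph{enlargement} of $\pR'$.
An enlargement of a regular pencil is regular, and the inclusion induces an isomorphism of cokernels.
So charts remain charts.

Now let $\pR$ and $\pR'$ be any regular pencils, let $j\colon P\to R$ be a chart, and let $i'\colon P\to R'$ be $B$-linear.
The direct sum of the two pencils induces a pencil on
\[
E'':=E\oplus E',\qquad R'':=(R\oplus R')/\{(jx,-i'x):x\in P\}.
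\]
We say that it is obtained by \emph{gluing} along $j$ and $i'$.
If $R=jP\oplus R_0$, then $R''=R'\oplus R_0$.
Hence the glued pencil is an enlargement of $\pR'$, with quotient $\pR/j$.
If $i'$ is a chart as well, then it is also an enlargement of $\pR$.
\end{pgr}

Let $P$ and $P'$ be $B$-modules.
A map $g\colon P_A\to P'_A$ is \emph{algebraic} if its matrix entries lie in the ${}^*$-algebra generated by $B$ and $w$.
Such maps are dense.
A \emph{linearization} of $g$ is a triple $(\pR,i,j)$ consisting of a regular pencil, a $B$-linear map $i\colon P\to R$ and a chart $j\colon P'\to R$ such that $\bar{\imath}=\bar{\jmath}g$.

\begin{lma}
\label{prp:linearize}
Every algebraic map has a linearization.
\end{lma}
\begin{proof}
For a map induced from $B$, take $E=0$ and $R=P'$.
For $w\colon pA\to qA$, take $E=\CC$ and $R=pB\oplus qB$, and let $\alpha=i$ and $\beta=j$ be the two inclusions.
Then $Tx=(x,-wx)$, both $i$ and $j$ are charts, and $\bar{\imath}=\bar{\jmath}w$.
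Exchanging $i$ and $j$ gives a linearization of $w^*$.

Let $(\pR,i,j)$ and $(\pR',i',j')$ be linearizations of $g\colon P_A\to P'_A$ and $g'\colon P'_A\to P''_A$.
Glue along $j$ and $i'$ to obtain $\pR''$.
In this pencil $j'$ is a chart, and $\bar{\imath}=\bar{\jmath}g=\bar{\imath}'g=\bar{\jmath}'g'g$.
So $(\pR'',i,j')$ is a linearization of $g'g$.

Linearizations also pass to direct sums.
A sum $g_1+g_2$ is the composition of $g_1\oplus g_2$ with two maps induced from $B$.
Every algebraic map is built from the maps in the first paragraph by compositions and sums.
\end{proof}

\begin{thm}
\label{prp:Bergman}
Let $B$ be a unital \ca, and let $p$ and $q$ be nonzero projections in matrix algebras over $B$.
Then the inclusion of $B$ into $A:=B\langle p\sim q\rangle$ induces an isomorphism
\[
V(B)/([p]=[q])\cong V(A).
\]
\end{thm}
\begin{proof}
We may assume that $p,q\in B$.

To show surjectivity, let $X$ be an $A$-module.
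By Lemma~\ref{prp:adjoin}(2), there are $B$-modules $P$ and $P'$ with $X\oplus P_A\cong P'_A$.
So $X$ is the cokernel of a split map $g\colon P_A\to P'_A$, and after a small perturbation $g$ is algebraic.
Let $(\pR,i,j)$ be a linearization of $g$.
Then $\pR/i$ is regular, and its operator has cokernel $X$.
The set $L(\pR/i)$ is nonempty and open, so it contains an invertible form.
By Lemma~\ref{prp:cokernel}, the class $[X]$ comes from $V(B)$.

To show injectivity, let $P$ and $P'$ be $B$-modules with $P_A\cong P'_A$.
Choose an algebraic isomorphism and a linearization $(\pR,i,j)$ of it.
Both $i$ and $j$ are charts.
By \eqref{eq:chart}, the function $m$ takes the values $[P]$ and $[P']$ on $L(\pR)$.
By Lemma~\ref{prp:wall}, the class of $m(Q)$ in $V(B)/([p]=[q])$ is locally constant in $Q$.
Since $L(\pR)$ is convex, this class is constant.
\end{proof}

\begin{cor}
\label{prp:freeProduct}
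Let $A_1$ and $A_2$ be unital \ca{}s with a common unital, finite-dimensional subalgebra $C$.
Then $V(A_1*_CA_2)$ is the pushout of the monoids $V(A_1)$ and $V(A_2)$ over $V(C)$.
\end{cor}
\begin{proof}
Let $c^k_{ij}$ be matrix units for the simple summands of $C$.
Adjoin to $A_1\oplus A_2$, for each $k$, a partial isometry $w_k$ from $(c^k_{11},0)$ to $(0,c^k_{11})$.
This is the same as adjoining one partial isometry $W=\sum_{k,i}(0,c^k_{i1})w_k(c^k_{1i},0)$ from $(1,0)$ to $(0,1)$ that intertwines the two copies of $C$.
The resulting algebra is therefore $M_2(A_1*_CA_2)$.
Now apply Theorem~\ref{prp:Bergman} once for each $k$.
\end{proof}

\begin{pgr}
A \emph{finitely separated graph} $(E,C)$ is a directed graph together with, for each vertex $v$, a partition $C_v$ of the edges emitted by $v$ into finite, nonempty sets; see \cite{AG11}.
Let $r(e)$ denote the range of an edge $e$.
The algebra $C^*(E,C)$ is universally generated by orthogonal projections, one for each vertex, and, for each $X\in C_v$, by a row $(e)_{e\in X}$ that is a partial isometry from $\bigoplus_{e\in X}r(e)$ to $v$.
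The monoid $M(E,C)$ is generated by the vertices, with the relations $v=\sum_{e\in X}r(e)$.
\end{pgr}

\begin{cor}
\label{prp:separated}
For every finitely separated graph, the natural map $M(E,C)\to V(C^*(E,C))$ is an isomorphism.
Every conical monoid $M$ is isomorphic to $V(A)$ for some \ca{} $A$.
One can take $A$ separable if $M$ is countable, and unital with $[1]=u$ if $u$ is a given order unit.
\end{cor}
\begin{proof}
For a finite graph with $n$ vertices, apply Theorem~\ref{prp:Bergman} repeatedly, starting from $\CC^n$.
In general, both sides are inductive limits over the finite subgraphs whose edge sets are unions of sets in the partitions.

Given $M$, take its nonzero elements as vertices.
For each pair of vertices $x,y$, let $x+y$ emit a set of two edges with ranges $x$ and $y$.
Then $M(E,C)\cong M$.
An order unit gives a full projection, and we may pass to its corner.
\end{proof}

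\section{A homotopy invariant for unitaries}

We continue with $A=B\langle p\sim q\rangle$ and $p,q\in B$.
Let $\mathbb{F}$ be the free group with one generator $x_s$ for each $s\in V(B)$, including $s=0$.

\begin{pgr}
Let $\pR$ be a regular pencil.
For $k\geq 1$, the forms in $L(\pR)$ with $k$-dimensional kernel make up a submanifold $Z_k$ of real codimension $k^2$.
The hypersurface $Z_1$ is co-oriented by the sign of the eigenvalue that is close to zero.
By Lemma~\ref{prp:wall}, the function $m$ is locally constant on $Z_1$.

We call a smooth path $\gamma$ in $L(\pR)$ \emph{generic} if it has invertible endpoints and is transverse to every $Z_k$.
Such a path avoids $Z_k$ for $k\geq 2$ and meets $Z_1$ at finitely many times $t_1<\ldots<t_n$.
Set $\varepsilon_l:=1$ if the small eigenvalue passes from positive to negative at time $t_l$, and $\varepsilon_l:=-1$ otherwise.
The \emph{word} of $\gamma$ is
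\[
x_{m(\gamma(t_n))}^{\varepsilon_n}\cdots x_{m(\gamma(t_1))}^{\varepsilon_1}\in\mathbb{F}.
\]
Any two invertible Lyapunov forms are joined by a generic path.
\end{pgr}

\begin{lma}
\label{prp:word}
The word of a generic path depends only on its endpoints.
\end{lma}
\begin{proof}
Since $L(\pR)$ is open and convex, two generic paths with the same endpoints are smoothly homotopic relative to the endpoints.
We may choose the homotopy transverse to every $Z_k$.
As $Z_k$ has codimension at least four for $k\geq 2$, the homotopy meets only $Z_1$.
The preimage of $Z_1$ in the square is then a compact one-manifold, that is, a finite disjoint union of circles and of arcs that end on the boundary.
On each arc, $m$ is constant.
Reading around the boundary, the two ends of an arc give inverse letters.
Since the arcs are disjoint, we can cancel these letters one pair at a time, beginning with an outermost arc.
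\end{proof}

Let $i$ and $j$ be charts of $\pR$.
The subsets $L(\pR/i)$ and $L(\pR/j)$ of $L(\pR)$ are nonempty and convex, and they consist of invertible forms.
By Lemma~\ref{prp:word}, all generic paths from the first set to the second have the same word.
We denote it by $\Theta(\pR,i,j)$.

\begin{lma}
\label{prp:enlarge}
Let $i$ and $j$ be charts of $\pR$, and let $\pR''$ be an enlargement of $\pR$.
Then $\Theta(\pR'',i,j)=\Theta(\pR,i,j)$.
\end{lma}
\begin{proof}
Write $E''=E\oplus E'$, and let $Q'$ be a Lyapunov form on $E'$ for the acyclic quotient pencil.
Let $K\subseteq L(\pR)$ be compact.
We claim that $Q\oplus\lambda Q'\in L(\pR'')$ for all $Q\in K$, once $\lambda$ is sufficiently large.

Given $Q\in K$ and a solution $(\xi+\xi',\eta+\eta')$ of $\pR''$ of norm one, set
\[
f:=Q(\xi)-Q(\eta),\qquad h:=Q'(\xi')-Q'(\eta').
\]
These are continuous functions on the compact space $K\times\Sigma(\pR'')$.
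The pair $(\xi',\eta')$ is a solution of the quotient pencil.
Hence $h\geq 0$, with equality only if $(\xi',\eta')=0$.
In that case $(\xi,\eta)$ is a nonzero solution of $\pR$, and $f>0$.
So $h$ is bounded away from zero on the compact set where $f\leq 0$.
It follows that $f+\lambda h>0$ for large $\lambda$, which proves the claim.

By Lemma~\ref{prp:acyclic}, $Q'$ and $Y_{Q'}$ are invertible.
So $Q\oplus\lambda Q'$ has the same kernel as $Q$.
The map $Y_{Q\oplus\lambda Q'}$ is block triangular with diagonal blocks $Y_Q$ and $Y_{Q'}$, whence $m(Q\oplus\lambda Q')=m(Q)$.

Let $\gamma$ be a generic path from $L(\pR/i)$ to $L(\pR/j)$.
For large $\lambda$, the path $\gamma\oplus\lambda Q'$ is generic in $L(\pR'')$ and has the same word.
The pencils $\pR''/i$ and $\pR''/j$ are enlargements of $\pR/i$ and $\pR/j$, with the same quotient as before.
Applying the claim to them, we see that for large $\lambda$ this path starts in $L(\pR''/i)$ and ends in $L(\pR''/j)$.
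\end{proof}

\begin{thm}
\label{prp:Theta}
To every isomorphism $g\colon P_A\to P'_A$, where $P$ and $P'$ are $B$-modules, one can assign $\Theta(g)\in\mathbb{F}$ such that:
\begin{enumerate}
\item
$\Theta$ is locally constant, and $\Theta(g'g)=\Theta(g')\Theta(g)$.
\item
$\Theta(g)=1$ if $g$ is induced from $B$.
\item
For every $B$-module $S$, the isomorphism $w\oplus 1\colon(pB\oplus S)_A\to(qB\oplus S)_A$ satisfies $\Theta(w\oplus 1)=x_{[S]}$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $g_0,g_1\colon P_A\to P'_A$ be algebraic, and assume that $g_t:=(1-t)g_0+tg_1$ is an isomorphism for all $t\in[0,1]$.
Let $(\pR_0,i_0,j_0)$ and $(\pR_1,i_1,j_1)$ be linearizations of $g_0$ and $g_1$.
We claim that
\[
\Theta(\pR_0,i_0,j_0)=\Theta(\pR_1,i_1,j_1).
\]
Gluing along $j_0$ and $j_1$ gives a common enlargement $\pR$, in which $j_0$ and $j_1$ become one chart $j$.
The map $i_t:=(1-t)i_0+ti_1$ induces $\bar{\jmath}g_t$, so it is a chart.
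Let $e_t$ be its range projection, which is continuous in $t$.
The pencil $\pR/i_t$ has the same solutions as $(E,R,(1-e_t)\alpha,(1-e_t)\beta)$.
By Proposition~\ref{prp:Lyapunov}, a form in $L(\pR/i_t)$ belongs to $L(\pR/i_{t'})$ for all $t'$ near $t$.
Hence $\Theta(\pR,i_t,j)$ is independent of $t$, and the claim follows from Lemma~\ref{prp:enlarge}.

Taking $g_0=g_1$, we see that $\Theta(g):=\Theta(\pR,i,j)$ is well defined for an algebraic isomorphism $g$ with linearization $(\pR,i,j)$.
The claim also shows that $\Theta$ is constant on the algebraic maps in any open ball of isomorphisms.
So $\Theta$ extends uniquely to a locally constant function on all isomorphisms.

It suffices to check multiplicativity for algebraic isomorphisms $g$ and $g'$, with linearizations $(\pR,i,j)$ and $(\pR',i',j')$.
Gluing along $j$ and $i'$ gives a common enlargement $\pR''$.
Concatenating paths and using Lemma~\ref{prp:enlarge}, we get
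\[
\Theta(g'g)=\Theta(\pR'',i,j')=\Theta(\pR'',i',j')\,\Theta(\pR'',i,j)=\Theta(g')\Theta(g).
\]

Statement~(2) holds because we can take $E=0$.
For~(3), take $E=\CC$ and $R=pB\oplus qB\oplus S$.
Let $\alpha$, $\beta$, $i$ and $j$ be the inclusions of $pB$, $qB$, $pB\oplus S$ and $qB\oplus S$.
This is a linearization of $w\oplus 1$.
We have $L(\pR)=\mathbb{R}$, $L(\pR/i)=(0,\infty)$, $L(\pR/j)=(-\infty,0)$ and $m(0)=[S]$.
\end{proof}

\section{Realizing monoids by simple \texorpdfstring{$C^*$}{C*}-algebras}

\begin{pgr}
A \emph{Bergman algebra} is a \ca{} $D=B\langle p_1\sim q_1\rangle\cdots\langle p_n\sim q_n\rangle$, where the \emph{base} $B$ is finite-dimensional and the $p_\nu,q_\nu$ are nonzero projections in a matrix algebra $M_h(B)$.
We denote the adjoined partial isometries by $w_\nu$.
By Theorem~\ref{prp:Bergman}, $V(D)$ is the quotient of the finitely generated, free monoid $V(B)$ by the \emph{defining relations} $[p_\nu]=[q_\nu]$.

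In this section, inclusions and representations need not be unital.
\end{pgr}

The following construction enlarges a Bergman algebra so that the ideal generated by a given element contains a given projection.

\begin{pgr}
\label{pgr:blowup}
Let $D$ be a Bergman algebra, let $e\in B$ be a projection, and let $a\in eDe$ be positive and nonzero.
Choose a unital representation $H$ of $D$ and a unit vector $\xi\in eH$ with $3\delta:=\langle a\xi,\xi\rangle>0$.
Choose a polynomial $a_0$ in the elements of $B$ and the entries of the $w_\nu$ and $w_\nu^*$ such that $\|a-a_0\|\leq\delta$.
Let $d$ be its degree, where elements of $B$ have degree zero.
The monomials of degree at most $d$, applied to $\xi$, span a finite-dimensional, $B$-invariant subspace $H_0\subseteq H$.

Set $B':=B\oplus\End(H_0)$, and embed $B$ into it by $b\mapsto(b,b|_{H_0})$.
Let $z_\nu\in M_h(\End(H_0))$ be the partial isometry that agrees with $w_\nu$ on
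\[
\big\{\zeta\in p_\nu H_0^h : w_\nu\zeta\in H_0^h\big\}
\]
and vanishes on the orthogonal complement of this space.
In $M_h(B')$, set $p_\nu':=p_\nu-z_\nu^*z_\nu$ and $q_\nu':=q_\nu-z_\nu z_\nu^*$.
Let $D'$ be the Bergman algebra with base $B'$ and with partial isometries $w_\nu'$ from $p_\nu'$ to $q_\nu'$.
The embedding of $B$ extends to a ${}^*$-homomorphism
\[
D\to D',\qquad w_\nu\mapsto w_\nu'+z_\nu.
\]
It has a left inverse $\kappa$, which kills $\End(H_0)$ and sends $w_\nu'$ to $w_\nu$.
We regard $D$ as a subalgebra of $D'$.

Let $k\in\End(H_0)$ be the projection onto $\CC\xi$, and note that $k\leq e$.
Given $N\geq 1$, let $\rho$ be the unit of a new summand $\CC$, and set
\[
D'':=(D'\oplus\CC\rho)\langle e+\rho\sim k\otimes 1_N\rangle.
\]
This is a Bergman algebra with base $B'':=B\oplus\End(H_0)\oplus\CC\rho$.
We view the new partial isometry as a column $W$, and we let $v_1,\ldots,v_N\in kD''e$ be the entries of $We$.

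We have $V(B'')=V(B)\times\NN\times\NN$.
For $y\in V(B)$, let $r(y)$ be its rank in the representation $H_0$, and let $d_\nu$ be the rank of $z_\nu$.
The map $V(D)\to V(D'')$ is induced by $y\mapsto(y,r(y),0)$, and the defining relations of $D''$ are
\begin{align}
\big([p_\nu],\,r([p_\nu])-d_\nu,\,0\big)&=\big([q_\nu],\,r([q_\nu])-d_\nu,\,0\big), \label{eq:old}\\
\big([e],\,r([e]),\,1\big)&=(0,N,0). \label{eq:new}
\end{align}
Only the last step of the construction depends on $N$.
\end{pgr}

\begin{lma}
\label{prp:full}
In the situation of~\ref{pgr:blowup}, we have $\sum_iv_i^*av_i\geq\delta e$.
\end{lma}
\begin{proof}
For $\eta\in H_0$, let $\theta_\eta\in\End(H_0)$ be the operator that sends $\xi$ to $\eta$ and vanishes on $\xi^\perp$.
We use the same notation for columns.
In $D'$ we have $b\theta_\eta=\theta_{b\eta}$ for $b\in B$.

Let $\eta$ be the image of $\xi$ under a monomial of degree less than $d$.
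Place $\eta$ in one coordinate of $H_0^h$, and apply $p_\nu$ to obtain a vector $\zeta$.
Then $w_\nu\zeta\in H_0^h$, so $\zeta$ lies in the initial space of $z_\nu$.
Hence $p_\nu'\theta_\zeta=0$, and $(w_\nu'+z_\nu)\theta_\zeta=\theta_{w_\nu\zeta}$.
This shows that $x\theta_\eta=\theta_{x\eta}$ for every entry $x$ of $w_\nu$.
The same argument with $q_\nu$ and $z_\nu^*$ applies to the entries of $w_\nu^*$.

By induction on the degree, $a_0k=\theta_{a_0\xi}$, and so $ka_0k=\langle a_0\xi,\xi\rangle k$.
It follows that $\|kak-3\delta k\|\leq 2\delta$, and thus $kak\geq\delta k$.
Finally, $kv_i=v_i$ and $\sum_iv_i^*v_i=e$.
\end{proof}

The monoid $V(D'')$ is larger than $V(D)$.
We will keep the elements $v_i$ but not $k$, and we use indices to control which classes can then occur.
For the rest of this section, $M$ is a countable, simple, conical monoid.

\begin{pgr}
Let $\pi$ and $\pi'$ be representations of a \ca{} $D$ on the same separable Hilbert space such that $\pi(x)-\pi'(x)$ is compact for all $x\in D$.
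It suffices to check this on generators.
The relative index of the projections $\pi(f)$ and $\pi'(f)$ defines a homomorphism $\chi\colon V(D)\to\ZZ$.
If $\pi(f)-\pi'(f)$ has finite rank, then $\chi([f])$ is its trace.
Given a subalgebra $A\subseteq D$, we call a homomorphism $V(D)\to\ZZ$ \emph{$A$-null} if it arises from such a pair with $\pi|_A=\pi'|_A$.
It then vanishes on the image of $V(A)$.
\end{pgr}

\begin{dfn}
A \emph{stage} $(D,A,S,\psi)$ consists of:
\begin{itemize}
\item
a Bergman algebra $D$, and a nonzero sub-\ca{} $A\subseteq D$ that has a unit $e$ belonging to the base of $D$;
\item
the common kernel $S\subseteq V(D)$ of finitely many $A$-null homomorphisms;
\item
a homomorphism $\psi\colon S\to M$ with $\psi^{-1}(0)=\{0\}$.
\end{itemize}
We also write $\psi$ for the composition $V(A)\to S\to M$.
A stage $(D_1,A_1,S_1,\psi_1)$ \emph{extends} this one if $D\subseteq D_1$ and $A\subseteq A_1$, and if $\psi_1$ composed with $V(A)\to V(A_1)$ is $\psi$.
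\end{dfn}

\begin{lma}
\label{prp:easySteps}
Let $(D,A,S,\psi)$ be a stage.
\begin{enumerate}
\item
Every nonzero $x\in M$ belongs to $\psi_1(V(A_1))$ for some extension.
\item
Let $f$ and $g$ be projections in matrix algebras over $A$ with $\psi([f])=\psi([g])$.
Then $[f]=[g]$ in $V(A_1)$ for some extension.
\end{enumerate}
\end{lma}
\begin{proof}
(1)
Take $D_1:=D\oplus\CC$ and $A_1:=A\oplus\CC$, and extend all representations by zero.
Then $S_1=S\times\NN$, and we set $\psi_1(s,n):=\psi(s)+nx$.

(2)
If $\psi([f])=0$, then $f=g=0$.
Otherwise, set $D_1:=D\langle f\sim g\rangle$.
By Theorem~\ref{prp:Bergman}, $f$ and $g$ are equivalent over $D$ to projections over the base, so $D_1$ is a Bergman algebra with the same base.
Let $A_1$ be generated by $A$ and the entries of the new partial isometry from $f$ to $g$.

Let $(\pi,\pi')$ be one of the pairs defining $S$.
Add the same faithful representation of countably infinite multiplicity to $\pi$ and $\pi'$.
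Then $\pi(f)=\pi'(f)$ and $\pi(g)=\pi'(g)$ have infinite rank.
We extend $\pi$ and $\pi'$ to $D_1$ using the same partial isometry between these projections.
This gives $A_1$-null homomorphisms on $V(D_1)=V(D)/([f]=[g])$ that are induced by the given ones.
Their common kernel $S_1$ is the image of $S$.
Since $[f],[g]\in S$, we have $z\in S$ whenever $z+[f]\in S$ or $z+[g]\in S$.
Hence $S_1=S/([f]=[g])$, and $\psi$ descends to $S_1$.
\end{proof}

\begin{lma}
\label{prp:index}
Let $(D,A,S,\psi)$ be a stage, and apply~\ref{pgr:blowup} to the unit $e$ of $A$ and a nonzero $a\in A_+$.
Set $A'':=C^*(A,v_1,\ldots,v_N)$.
If $\chi$ is $A$-null, then $(y,j,l)\mapsto\chi(y)$ defines an $A''$-null homomorphism on $V(D'')$.
So does $(y,j,l)\mapsto j+lN-r(y)$.
\end{lma}
\begin{proof}
Let $\chi$ be given by $(\pi,\pi')$.
Extend $\pi\kappa$ and $\pi'\kappa$ by zero to $D'\oplus\CC\rho$, and add to both the same faithful representation of countably infinite multiplicity.
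The resulting representations agree on $A$, $k$ and $\rho$, and they give infinite rank to $e+\rho$ and $k$.
Extend them to $D''$ using the same operator for $W$.
This pair proves the first statement.

For the second, let $\sigma$ be a faithful, unital representation of $D'$ of infinite multiplicity on a separable space $H_1$.
The summand $\End(H_0)$ of $B'$ acts on a subspace $H_0\otimes H'$ of $H_1$, with $H'$ infinite-dimensional.
Let $\lambda$ be a rank-one projection on $H'$.
For $(b,x)\in B\oplus\End(H_0)$, set
\[
\sigma'(b,x):=\sigma(b,x)+(b|_{H_0}-x)\otimes\lambda,\qquad
\sigma'(w_\nu'):=\sigma(w_\nu')+z_\nu\otimes\lambda.
\]
The first formula defines a representation of $B'$.
We have orthogonal sums $\sigma'(p_\nu')=\sigma(p_\nu')+z_\nu^*z_\nu\otimes\lambda$ and $\sigma'(q_\nu')=\sigma(q_\nu')+z_\nu z_\nu^*\otimes\lambda$.
So $\sigma'$ is a representation of $D'$.
It agrees with $\sigma$ on $(b,b|_{H_0})$ and on $w_\nu'+z_\nu$, and therefore on $D$.
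Further, $\sigma(k)-\sigma'(k)=k\otimes\lambda$ has rank one.

On $H_1\oplus\ell^2\oplus\CC^N$, let $\sigma(\rho)$ and $\sigma'(\rho)$ be the projections onto $\ell^2\oplus\CC^N$ and $\ell^2$.
Let $\sigma'(W)$ be any unitary from $\sigma(e)H_1\oplus\ell^2$ onto $(\sigma'(k)H_1)^N$.
Let $\sigma(W)$ be its direct sum with a unitary from $\CC^N$ onto $((k\otimes\lambda)H_1)^N$.
We obtain representations of $D''$ that agree on $D$ and on $We$, and that differ by finite-rank operators on the generators.
Taking the trace of $\sigma-\sigma'$ on $B''$, we find the index $j+lN-r(y)$.
\end{proof}

\begin{lma}
\label{prp:fullStep}
Let $(D,A,S,\psi)$ be a stage, and let $a\in A_+$ be nonzero.
Then there is an extension $(D'',A'',S'',\psi'')$ such that the ideal of $A''$ generated by $a$ contains the unit $e$ of $A$.
\end{lma}
\begin{proof}
Let $D''$ and $A''$ be as in Lemma~\ref{prp:index}, for a value of $N$ to be chosen below.
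Then $e$ is the unit of $A''$, and it lies in the ideal generated by $a$, by Lemma~\ref{prp:full}.
Let $Y\subseteq V(B)$ be the preimage of $S$, and write $\psi$ also for the induced map on $Y$.
The common kernel $S''$ of the homomorphisms from Lemma~\ref{prp:index} consists of the classes of the triples
\begin{equation}
\label{eq:triples}
(y,j,l)\quad\text{with } y\in Y \text{ and } r(y)=j+lN.
\end{equation}
Set $\varepsilon:=\psi([e])$.
We want to send such a triple to $\psi(y)-l\varepsilon$, and we have to give this difference a meaning in $M$.

By Gordan's lemma, the solutions in $\NN^n$ of finitely many homogeneous linear equations over $\ZZ$ form a finitely generated monoid.
So $Y$ has finitely many nonzero generators $y_1,\ldots,y_t$.
The elements $g_i:=\psi(y_i)$ are nonzero, hence order units of $M$.
For all $i,i'$, choose $h_{ii'}\in M$ such that $g_{i'}+h_{ii'}$ is a multiple of $g_i$.
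Let $M_0$ be the submonoid generated by all $g_i$ and $h_{ii'}$.
It contains $\psi(Y)$, and each $g_i$ is an order unit of $M_0$.

Let $G$ be the Grothendieck group of $M_0$.
By R\'edei's theorem \cite{Red65}, every congruence on a finitely generated commutative monoid is finitely generated.
Applying this to the kernel congruence of $M_0\to G$, we find a nonzero $c\in M_0$ such that $x+c=x'+c$ whenever $x$ and $x'$ have the same image in $G$.
Then $I:=c+M_0$ maps injectively to $G$, and $I+M_0\subseteq I$.
Choose $L\geq 1$ with $Lg_i\in\varepsilon+I$ for all $i$, and choose
\[
N\geq Lt\max_ir(y_i).
\]
If $y\in Y$ satisfies $r(y)\geq lN$ with $l\geq 1$, then any expression of $y$ as a sum of generators uses some $y_i$ at least $lL$ times.
Therefore
\begin{equation}
\label{eq:large}
\psi(y)\in l\varepsilon+I.
\end{equation}

For a triple as in \eqref{eq:triples}, set $\psi''(y,j,l):=\psi(y)$ if $l=0$.
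If $l\geq 1$, let $\psi''(y,j,l)$ be the unique element of $I$ whose image in $G$ is $\psi(y)-l\varepsilon$; it exists by \eqref{eq:large}.
This map is additive: if one of two summands has $l\geq 1$, then both sides of the required equation lie in $I$ and have the same image in $G$.

A step along \eqref{eq:old} changes neither $\psi(y)$ nor $l$.
A step along \eqref{eq:new} joins triples
\[
(y,\,j+N,\,l)\quad\text{and}\quad(y+[e],\,j+r([e]),\,l+1).
\]
Their values have the same image in $G$, and both lie in $I$.
Indeed, this is only in question for the first triple when $l=0$, and then $r(y)\geq N$, so that \eqref{eq:large} applies.
Thus $\psi''$ is well defined on $S''$.

We have $\psi''(y,r(y),0)=\psi(y)$, so $\psi''$ is compatible with $\psi$.
Since $0\notin I$, a triple with value zero has $l=0$, hence $y=0$, and hence $j=0$.
\end{proof}

\begin{thm}
\label{prp:simple}
Let $M$ be a countable, simple, conical monoid, and let $u\in M$ be nonzero.
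Then there is a separable, unital, simple \ca{} $A$ with $(V(A),[1])\cong(M,u)$.
\end{thm}
\begin{proof}
Start with $D_0=A_0=\CC$, $S_0=\NN$ and $\psi_0(1)=u$.
We construct a sequence of stages $(D_n,A_n,S_n,\psi_n)$, each extending the previous one.
Every $A_n$ is separable, so $V(A_n)$ is countable.
Choose a countable, dense subset of $(A_n)_+$.
Let $X_n$ consist of the nonzero elements $(a-\delta)_+$, where $a$ belongs to this subset and $\delta>0$ is rational.
Every nonzero closed ideal of $A_n$ meets $X_n$.

There are countably many tasks:
\begin{itemize}
\item
Lemma~\ref{prp:easySteps}(1), for each nonzero element of $M$;
\item
Lemma~\ref{prp:easySteps}(2), for each $n$ and each pair in $V(A_n)$ with the same image in~$M$;
\item
Lemma~\ref{prp:fullStep}, for each $n$ and each element of $X_n$.
\end{itemize}
By a diagonal enumeration, we arrange that each task is carried out at some stage after it has appeared.

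Let $A_\infty$ be the inductive limit of the $A_n$.
The maps $\psi_n$ induce a homomorphism $V(A_\infty)=\varinjlim V(A_n)\to M$.
It is surjective by the first kind of task and injective by the second.
A nonzero closed ideal of $A_\infty$ has nonzero intersection with $A_n$ for all large $n$, and so it meets $X_n$.
By the third kind of task, it contains the unit of $A_n$.
Hence $A_\infty$ is simple.
Let $A$ be the corner of a matrix algebra over $A_\infty$ given by a projection that corresponds to $u$.
\end{proof}

\begin{cor}
Every countable, simple, ordered abelian group with a nonzero order unit is isomorphic to $(K_0(A),K_0(A)_+,[1])$ for a separable, unital, simple, stably finite \ca{} $A$ with cancellation of projections.
\end{cor}
\begin{proof}
Apply Theorem~\ref{prp:simple} to the positive cone.
\end{proof}

\begin{exa}
For $n\geq 2$, the monoid $\{0,u,2u,\ldots,nu\}$ with $(n+1)u=nu$ is simple and conical.
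So there is a unital, simple \ca{} $A$ that has exactly $n$ classes of nonzero projections in its stabilization, and such that $M_{n-1}(A)$ is finite while $M_n(A)$ is properly infinite.
\end{exa}

\section{The \texorpdfstring{$K_1$}{K1}-injectivity problem}

\begin{pgr}
\label{pgr:BRR}
Blanchard, Rohde and R{\o}rdam showed in \cite[Theorem~5.5]{BRR08} that the following statements are equivalent:
\begin{enumerate}
\item
Every unital, properly infinite \ca{} is $K_1$-injective.
\item
For every compact Hausdorff space $X$, a unital $C(X)$-algebra is properly infinite if all its fibers are.
\item
Every pullback of two unital, properly infinite \ca{}s along surjective ${}^*$-homomorphisms is properly infinite.
\item
The full unital free product $\OO_\infty*\OO_\infty$ is $K_1$-injective.
\end{enumerate}
\end{pgr}

\begin{thm}
\label{prp:K1}
Let $B$ be a unital \ca{} that contains a nonunitary isometry~$s$.
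Let $A:=B*C(\TT)$ be the full unital free product, and let $w$ be the canonical unitary of $C(\TT)$.
Then $w$ and $\widetilde{w}:=sws^*+1-ss^*$ have the same class in $K_1(A)$, but they freely generate a free subgroup of $U(A)/U_0(A)$.

In particular, $\OO_2*\OO_2$ is not $K_1$-injective, and all statements in~\ref{pgr:BRR} are false.
\end{thm}
\begin{proof}
We have $A=B\langle 1\sim 1\rangle$.
By Theorem~\ref{prp:Theta}, $\Theta$ induces a homomorphism $U(A)/U_0(A)\to\mathbb{F}$, and $\Theta(w)=x_0$.
Set $f:=1-ss^*$.
The map $h\colon B\oplus fB\to B$, $h(x,y)=sx+y$, is an isomorphism of $B$-modules, and
\[
\widetilde{w}=h_A(w\oplus 1)h_A^{-1}.
\]
Hence $[\widetilde{w}]=[w]$ in $K_1(A)$, while $\Theta(\widetilde{w})=x_{[f]}$.
Since $[f]\neq 0$, the elements $x_0$ and $x_{[f]}$ are distinct free generators of $\mathbb{F}$.

If $B$ is properly infinite, then so is $A$.
Finally, if $s_1,s_2$ and $t_1,t_2$ are the generators of the two factors of $\OO_2*\OO_2$, then $t_i\mapsto ws_i$ defines an isomorphism $\OO_2*\OO_2\cong\OO_2*C(\TT)$.
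\end{proof}

The unitaries $w$ and $\widetilde{w}$ are distinguished by the size of the summand on which the free generator does not act.
To obtain a simple example, we make sure that this summand stays finite for $w$.

\begin{thm}
\label{prp:K1simple}
There is a separable, unital, simple \ca{} $A$ that contains $\OO_2$ unitally and such that $U(A)/U_0(A)$ contains a nonabelian free group.
In particular, $A$ is properly infinite and not $K_1$-injective.
\end{thm}
\begin{proof}
The algebra $D_0:=\OO_2*C(\TT)$ is a Bergman algebra with base $B_0=\CC e$.
Its two partial isometries are the unitary $w$ and the row $(s_1,s_2)$.
Set $A_0:=D_0$.
Given $A_n\subseteq eD_ne$, apply~\ref{pgr:blowup} to $e$ and a nonzero $a_n\in(A_n)_+$, with an integer $N_n$ to be chosen below.
Set $D_{n+1}:=D_n''$, let $B_{n+1}$ be its base, and let $A_{n+1}$ be generated by $A_n$ and the elements $v_i$.
As in the proof of Theorem~\ref{prp:simple}, Lemma~\ref{prp:full} allows us to choose the $a_n$ so that $A:=\varinjlim A_n$ is simple.
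Its unit is $e$.

By construction, in $D_n$ we have an orthogonal sum $w=w^{(n)}+z^{(n)}$.
Here $w^{(n)}$ is one of the adjoined partial isometries, from $p^{(n)}$ to $q^{(n)}$ say, and $z^{(n)}\in B_n$ is a partial isometry from $e-p^{(n)}$ to $e-q^{(n)}$.
Set $\sigma_n:=[e-p^{(n)}]\in V(B_n)$.
We claim that the $N_n$ can be chosen so that, in the free monoid $V(B_n)$, no side of a defining relation of $D_n$ lies below $\sigma_n$.

This holds for $\sigma_0=0$.
Assume that it holds for $\sigma_n$.
We have $\sigma_{n+1}=(\sigma_n,j,0)$ for some $j$ that does not depend on $N_n$.
Comparing first coordinates, we see that no side of \eqref{eq:old} lies below $\sigma_{n+1}$.
The left side of \eqref{eq:new} is excluded by its third coordinate.
The right side is excluded by choosing $N_n>j$.
This proves the claim.

Let $C_n$ be the Bergman algebra obtained from $B_n$ by adjoining all partial isometries except $w^{(n)}$.
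Then $D_n=C_n\langle p^{(n)}\sim q^{(n)}\rangle$, and $s_1,s_2\in C_n$.
By the claim and Theorem~\ref{prp:Bergman}, no other element of $V(B_n)$ has the same class as $\sigma_n$ in $V(C_n)$.
In particular, $\sigma_n\neq\sigma_n+[e]$ in $V(C_n)$.

We apply Theorem~\ref{prp:Theta} over $C_n$, viewing the unitaries of $eD_ne$ as automorphisms of the module induced from $eC_n$.
The unitary $w$ is the composition of $w^{(n)}\oplus 1_{(e-p^{(n)})C_n}$ with an isomorphism induced from $C_n$.
The row $(s_1,s_2)$ conjugates $w\oplus 1_{eC_n}$ to $\widetilde{w}:=s_1ws_1^*+s_2s_2^*$.
Therefore
\[
\Theta(w)=x_{\sigma_n},\qquad\Theta(\widetilde{w})=x_{\sigma_n+[e]},
\]
and these are distinct free generators.
So no nontrivial reduced word in $w$ and $\widetilde{w}$ belongs to $U_0(A_n)$, for any $n$.
Since $U(A)/U_0(A)=\varinjlim U(A_n)/U_0(A_n)$, the classes of $w$ and $\widetilde{w}$ freely generate a free subgroup of $U(A)/U_0(A)$.
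\end{proof}

Proposition~\ref{prp:Lyapunov} uses all representations of $B\langle p\sim q\rangle$.
Our arguments therefore do not apply to reduced free products, and they give no control over nuclearity.
This leaves the following:

\begin{qst}
Is every countable, simple, conical monoid the Murray--von Neumann semigroup of a simple, nuclear \ca?
Is every unital, nuclear, properly infinite \ca{} $K_1$-injective?
\end{qst}

\begin{thebibliography}{EHS$^+$26}

\bibitem[AE14]{AE14}
P.~Ara and R.~Exel, Dynamical systems associated to separated graphs, graph algebras, and paradoxical decompositions, \emph{Adv. Math.} \textbf{252} (2014), 748--804.

\bibitem[AG11]{AG11}
P.~Ara and K.~R. Goodearl, $C^*$-algebras of separated graphs, \emph{J. Funct. Anal.} \textbf{261} (2011), 2540--2568.

\bibitem[AMP07]{AMP07}
P.~Ara, M.~A. Moreno and E.~Pardo, Nonstable $K$-theory for graph algebras, \emph{Algebr. Represent. Theory} \textbf{10} (2007), 157--178.

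\bibitem[AB64]{AB64}
M.~Atiyah and R.~Bott, On the periodicity theorem for complex vector bundles, \emph{Acta Math.} \textbf{112} (1964), 229--247.

\bibitem[Ber74]{Ber74}
G.~M. Bergman, Modules over coproducts of rings, and Coproducts and some universal ring constructions, \emph{Trans. Amer. Math. Soc.} \textbf{200} (1974), 1--32 and 33--88.

\bibitem[BD78]{BD78}
G.~M. Bergman and W.~Dicks, Universal derivations and universal ring constructions, \emph{Pacific J. Math.} \textbf{79} (1978), 293--337.

\bibitem[BRR08]{BRR08}
E.~Blanchard, R.~Rohde and M.~R{\o}rdam, Properly infinite $C(X)$-algebras and $K_1$-injectivity, \emph{J. Noncommut. Geom.} \textbf{2} (2008), 263--282.

\bibitem[Cho80]{Cho80}
M.-D. Choi, The full $C^*$-algebra of the free group on two generators, \emph{Pacific J. Math.} \textbf{87} (1980), 41--48.

\bibitem[Cun81]{Cun81}
J.~Cuntz, $K$-theory for certain $C^*$-algebras, \emph{Ann. of Math. (2)} \textbf{113} (1981), 181--197.

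\bibitem[EHS80]{EHS80}
E.~G. Effros, D.~E. Handelman and C.-L. Shen, Dimension groups and their affine representations, \emph{Amer. J. Math.} \textbf{102} (1980), 385--407.

\bibitem[Ell96]{Ell96}
G.~A. Elliott, An invariant for simple $C^*$-algebras, in \emph{Canadian Mathematical Society 1945--1995, Vol.~3}, 1996, 61--90.

\bibitem[EV00]{EV00}
G.~A. Elliott and J.~Villadsen, Perforated ordered $K_0$-groups, \emph{Canad. J. Math.} \textbf{52} (2000), 1164--1191.

\bibitem[EHS$^+$26]{EHS26}
S.~Evington, S.~Hua, C.~Schafhauser, A.~Seth, A.~Tikuisis and S.~White, Regular simple nuclear $C^*$-algebras, preprint, arXiv:2610.09390, 2026.

\bibitem[HMP04]{HMP04}
J.~W. Helton, S.~McCullough and M.~Putinar, A non-commutative Positivstellensatz on isometries, \emph{J. Reine Angew. Math.} \textbf{568} (2004), 71--80.

\bibitem[Hig40]{Hig40}
G.~Higman, The units of group-rings, \emph{Proc. London Math. Soc. (2)} \textbf{46} (1940), 231--248.

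\bibitem[Jia97]{Jia97}
X.~Jiang, Nonstable $K$-theory for $\mathcal{Z}$-stable $C^*$-algebras, preprint, arXiv:math/9707228, 1997.

\bibitem[OAI26]{OAI26}
OpenAI, Cuntz comparison and Jiang--Su absorption, preprint, github.com/openai/math, 2026.

\bibitem[Ran96]{Ran96}
A.~Rantzer, On the Kalman--Yakubovich--Popov lemma, \emph{Systems Control Lett.} \textbf{28} (1996), 7--10.

\bibitem[R\'ed65]{Red65}
L.~R\'edei, \emph{The theory of finitely generated commutative semigroups}, Pergamon Press, 1965.

\bibitem[Rie83]{Rie83}
M.~A. Rieffel, Dimension and stable rank in the $K$-theory of $C^*$-algebras, \emph{Proc. London Math. Soc. (3)} \textbf{46} (1983), 301--333.

\bibitem[Rie87]{Rie87}
M.~A. Rieffel, The homotopy groups of the unitary groups of non-commutative tori, \emph{J. Operator Theory} \textbf{17} (1987), 237--254.

\bibitem[R{\o}r95]{Ror95}
M.~R{\o}rdam, Classification of certain infinite simple $C^*$-algebras, \emph{J. Funct. Anal.} \textbf{131} (1995), 415--458.

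\bibitem[R{\o}r03]{Ror03}
M.~R{\o}rdam, A simple $C^*$-algebra with a finite and an infinite projection, \emph{Acta Math.} \textbf{191} (2003), 109--142.

\bibitem[RV98]{RV98}
M.~R{\o}rdam and J.~Villadsen, On the ordered $K_0$-group of universal free product $C^*$-algebras, \emph{$K$-Theory} \textbf{15} (1998), 307--322.

\bibitem[STW25]{STW25}
C.~Schafhauser, A.~Tikuisis and S.~White, Nuclear $C^*$-algebras: 99 problems, preprint, arXiv:2506.10902, 2025.

\bibitem[Thi20]{Thi20}
H.~Thiel, Ranks of operators in simple $C^*$-algebras with stable rank one, \emph{Comm. Math. Phys.} \textbf{377} (2020), 37--76.

\bibitem[Thi26]{Thi26}
H.~Thiel, Ranks of operators and pureness of $C^*$-algebras, preprint, arXiv:2610.06761, 2026.

\bibitem[Tho03]{Tho03}
K.~Thomsen, On the $KK$-theory and the $E$-theory of amalgamated free products of $C^*$-algebras, \emph{J. Funct. Anal.} \textbf{201} (2003), 30--56.

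\bibitem[Vil98]{Vil98}
J.~Villadsen, Simple $C^*$-algebras with perforation, \emph{J. Funct. Anal.} \textbf{154} (1998), 110--116.

\bibitem[Wal78]{Wal78}
F.~Waldhausen, Algebraic $K$-theory of generalized free products, \emph{Ann. of Math. (2)} \textbf{108} (1978), 135--256.

\end{thebibliography}

\end{document}
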